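\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\ep{\varepsilon}
\newcommand\Ms{\mathcal M_s}
\newcommand\Fib{\mathcal F}
\newcommand\Lt{\mathsf L}
\newcommand\Rt{\mathsf R}

\begin{document}

\title{Failure of Path Connectedness for Isentropes of Real Polynomials of Degree at Least~3}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
An isentrope is a level set of the topological entropy in the space of real polynomial interval maps of a given degree with all critical points in the interval. Isentropes are connected, by the theorems of Milnor--Tresser and Bruin--van Strien. We show that in every degree at least~3 infinitely many of them are not path connected. These isentropes are therefore neither contractible nor locally connected. For cubic polynomials this happens for a dense set of entropies in $(0,\log 2)$, which contains the logarithm of the golden mean. The obstruction lies in the unfolding of a real parabolic point. A path of constant entropy through this point would force a linear relation between translates of a transition function, which compares a Fatou coordinate with a coordinate of constant slope. We exclude the relation by a $2$-adic argument.
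\end{abstract}

{\footnotesize\noindent\textbf{Keywords} --- Topological entropy, isentropes, real polynomials, parabolic fixed point, unfoldings, Lavaurs transition\par
\noindent 2020 \textit{Mathematics Subject Classification}. 37E05 37B40 37F46 37F44}

\section{Introduction}

This paper deals with the topology of the level sets of the entropy for real polynomials. Let $P^b$ be the space of real polynomials $f$ of degree $b+1$ that map $[0,1]$ into itself, satisfy $f(0)=0$ and $f(1)\in\{0,1\}$, and have $b$ distinct critical points in $(0,1)$. The \emph{isentrope} of level $h$ is
$$
I_h=\{f\in P^b \mid h_{\rm top}(f|_{[0,1]})=h\}.
$$

The study of these sets belongs to the program of understanding how complexity grows in a family of maps. In the quadratic family the entropy is monotone, so each isentrope is a point or an interval \cite{MT}. Milnor proposed connectedness of the isentropes as the meaning of monotonicity when there are several parameters \cite{Mil}. Connectedness was proved by Milnor and Tresser for cubic polynomials \cite{MTr}, and by Bruin and van Strien in all degrees \cite{BvS15}. Kozlovski later gave another proof, based on maps of constant slope \cite{Koz}.

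One then wants to know what kind of connected sets the isentropes are. In the combinatorial model used in \cite{MTr,BvS15} they are contractible, and it has been asked whether the same is true for polynomials (see \cite{BvS15,vS}). The closest earlier result is due to Bruin and van Strien \cite{BvS13}. Using the passage of critical orbits through a saddle-node, they showed that isentropes need not be locally connected when $b\geq4$. This does not decide contractibility, since a comb is contractible. To our knowledge, contractibility and path connectedness were undecided for every $b\geq 2$, and local connectedness was undecided for cubic and quartic polynomials.

We answer these questions in the negative. \emph{For every $b\geq2$ there are infinitely many $h$ for which $I_h\subset P^b$ is not path connected} (Theorem~\ref{theo:all}). These isentropes are neither contractible nor locally connected (Corollary~\ref{cor:final}). \emph{For cubic polynomials, such values of $h$ are dense in $(0,\log2)$, and $h=\log\frac{1+\sqrt5}{2}$ is one of them} (Theorem~\ref{theo:cubic}).

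The approach has a parallel in the work of Godin and Rousseau on antiholomorphic parabolic points \cite{GR}. They unfold the parabolic point with a real parameter, so that the passage between its two sides is a translation compatible with the real structure. They then explain the absence of a global object, such as an invariant curve, by a mismatch of local models that survives in the limit. The object can exist only if a transition function has an extra translation symmetry.

Why should this matter for entropy? Consider a parabolic cycle that attracts all the critical points. When the cycle leaves the real line, the critical orbits cross the place where it was and escape. Two coordinates describe this escape. In the Fatou coordinate, the differences between the critical orbits are asymptotically constant. In the coordinate where the map has constant slope, keeping the entropy fixed is a linear condition on these orbits. Let $\ell$ be the transition function from the first coordinate to the second. Along a path, the Lavaurs translation takes all real values modulo $1$. A path of constant entropy therefore gives an identity
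$$
\sum_{j=1}^b C_j\,\ell(\sigma+\tau_j)=0\qquad\text{for all }\sigma\in\R .
$$
The function $\ell$ is constant on some intervals, so such an identity is very restrictive. It forces an arithmetic relation between the $C_j$, and we choose combinatorics for which this relation fails.

The Lavaurs transition is classical \cite{Lav,Dou,Shi}. The idea of letting its phase run along a hypothetical path was used by Komori and Nakane for stretching rays of real cubic polynomials \cite{KN}, and by Hubbard and Schleicher and by Inou and Mukherjee for the multicorns \cite{HS,IM}. Our Lemma~\ref{lem:relation} is a multimodal form of the horizontality condition for piecewise expanding maps (see \cite{BS}). Reduction modulo $2$ for a period equal to a power of $2$ appears in Tiozzo's work on unimodal maps \cite{Tio}.

The sections are arranged as follows.

Section~\ref{sec:prelim} recalls the models of constant slope and the Lavaurs transition.

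In Section~\ref{sec:cyclic}, we consider a model whose turning points all lie on one cycle, and we put its unfoldings in a prepared form.

In Section~\ref{sec:obstruction}, we derive the identity above and prove a general obstruction to the existence of paths.

Finally, in Section~\ref{sec:app}, we apply the obstruction to cubic polynomials and then to all degrees.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We fix the following conventions:
\begin{itemize}
\item $b\geq2$, $h>0$ and $s=e^h$;
\item $c_1<\dots<c_b$ are the critical points of $f\in P^b$, and $c_0=0$, $c_{b+1}=1$;
\item the \emph{lap} $l$ is $[c_l,c_{l+1}]$, for $0\le l\le b$, and $f$ increases on the even laps;
\item $f^n$ is the $n$-th iterate of $f$;
\item a \emph{$2$-adic valuation} is a valuation $v$ on $\overline\Q$ with $v(2)=1$ and $v(0)=+\infty$.
\end{itemize}
Since its critical points are all real, $f\in P^b$ has negative Schwarzian derivative, and so do its iterates. In particular $|(f^n)'|$ has no positive local minimum. This is the \emph{minimum principle} \cite{dMvS}.

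\subsection{Models of Constant Slope}
Let $\Ms$ be the set of continuous maps $F\colon[0,1]\to[0,1]$ with marked points $0=a_0\le a_1\le\dots\le a_{b+1}=1$, such that $F$ has slope $(-1)^ls$ on $[a_l,a_{l+1}]$, $F(0)=0$, and $F(1)$ equals $1$ for $b$ even and $0$ for $b$ odd. The map $F$ is determined by $(a_1,\dots,a_b)$.

\begin{deff}
A map $F\in\Ms$ is a \emph{model} of $f\in I_h$ if there is a continuous nondecreasing surjection $\lambda\colon[0,1]\to[0,1]$ with $\lambda\circ f=F\circ\lambda$ and $\lambda(c_j)=a_j$ for all $j$.
\end{deff}

We use two classical results.
\begin{description}
\item[(M1)] Every $f\in I_h$ has a model \cite[Theorem 7.4]{MT}.
\item[(M2)] Every $F\in\Ms$ with $0<a_1<\dots<a_b<1$ is a model of some $f\in I_h$.
\end{description}
The second one expresses that $P^b$ is a full family: some $f\in P^b$ has the same kneading data as $F$ (see \cite[\S II.4]{dMvS} and \cite{MTr}). The two maps then have the same entropy. The order preserving correspondence between the preimages of their turning points extends to $\lambda$, because these preimages are dense for $F$.

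\begin{lem}\label{lem:models}\hspace{0pt}
\begin{enumerate}
\item The map $\lambda$ is determined by $f$ and $F$.
\item The models of $f$ form a convex set in the coordinates $(a_1,\dots,a_b)$, and convex combinations of models correspond to convex combinations of the maps $\lambda$.
\item Let $f_n\to f$ in $I_h$, and let $(F_n,\lambda_n)$ be a model of $f_n$. Then a subsequence converges uniformly to a model $(F,\lambda)$ of $f$.
\end{enumerate}
\end{lem}
\begin{proof}
1. If $\lambda$ and $\lambda'$ both work, then $|\lambda(f^nx)-\lambda'(f^nx)|=s^n|\lambda(x)-\lambda'(x)|$ for all $n$. Hence $\lambda=\lambda'$.

2. A continuous nondecreasing surjection $\lambda$ defines a model if and only if
\begin{equation}\label{eq:linear}
\lambda(f(x))-\lambda(f(x'))=(-1)^ls\,\big(\lambda(x)-\lambda(x')\big)
\end{equation}
for all $x,x'$ in the lap $l$ and all $l$. This condition is linear in $\lambda$.

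3. Along a subsequence, the measures $d\lambda_n$ converge weakly to a probability measure $\mu$. By \eqref{eq:linear}, we have $\mu\{f(x)\}\geq s\mu\{x\}$ if $x$ is not critical, and $\mu\{f(x)\}\geq\frac s2\mu\{x\}$ if $x$ is critical. So the orbit of an atom meets the critical set infinitely often.

Hence, if $\mu$ has an atom, some periodic critical point is an atom. Let $k$ be its period. It has a closed interval neighbourhood $B$ that $f_n^k$ maps into itself as a contraction for all large $n$. The images of $\lambda_n(B)$ under the iterates of $F_n^k$ then shrink to a fixed point. But $F_n^k$ is finite-to-one and multiplies small distances to any of its fixed points by $s^k$. So $\lambda_n(B)$ is a point, which is a contradiction.

Thus $\mu$ has no atom, the $\lambda_n$ converge uniformly, and \eqref{eq:linear} passes to the limit.
\end{proof}

\subsection{Real Unfoldings of a Parabolic Point}
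Let $g_0$ be a real polynomial with $g_0(q)=q$, $g_0'(q)=1$ and $g_0''(q)>0$, and let $U=[q-\delta,q+\delta]$ with $\delta$ small. The attracting Fatou coordinate $\varphi$ is an increasing homeomorphism from $(q-\delta,q)$ to a right half-line. The repelling Fatou parametrisation $\psi$ is an increasing homeomorphism from a left half-line to $(q,q+\delta)$. They satisfy
$$
\varphi(g_0(x))=\varphi(x)+1,\qquad g_0(\psi(Z))=\psi(Z+1).
$$

Let $(g_r)_{r\geq0}$ be a continuous path of real polynomials of bounded degree, with $g_r(x)>x$ on $U$ for $r>0$. The two fixed points of $g_r$ near $q$ are then non-real and conjugate. We recall the unfolding of the Fatou coordinates in this situation (\cite{Lav,Dou,Shi}; see also \cite[Sections 4 and 5]{GR}). For small $r>0$ there are an increasing function $\Theta_r$ on $U$ with $\Theta_r\circ g_r=\Theta_r+1$, and real constants $T_r^\pm$, such that
\begin{equation}\label{eq:fatou}
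\Theta_r-T_r^-\to\varphi\ \text{ on }(q-\delta,q),\qquad
\Theta_r-T_r^+\to\psi^{-1}\ \text{ on }(q,q+\delta),
\end{equation}
locally uniformly as $r\to0$. The real number $T_r^--T_r^+$ is the \emph{Lavaurs translation}.

\begin{prop}[All Phases Occur]\label{prop:lavaurs}
Let $K\subset(q-\delta,q)$ be a compact interval. For every sufficiently negative $\sigma\in\R$ there are $r_n\to0^+$ and integers $N_n\to\infty$ such that the first $N_n$ iterates of $K$ under $g_{r_n}$ lie in $U$, and
$$
g_{r_n}^{N_n}(x)\to\psi(\varphi(x)+\sigma)\quad\text{uniformly on }K.
$$
\end{prop}
\begin{proof}
Fix $x_*\in K$ and let $w=\psi(\varphi(x_*)+\sigma)$. For small $r>0$, let $N(r)$ be the least $N$ with $g_r^N(x_*)\geq w$. It is finite and tends to $\infty$ as $r\to0$. It is locally constant near every $r$ for which $g_r^{N(r)}(x_*)\neq w$. Since intervals are connected, there are $r_n\to0^+$ with $g_{r_n}^{N_n}(x_*)=w$, where $N_n=N(r_n)$. By \eqref{eq:fatou}, $N_n+T^-_{r_n}-T^+_{r_n}\to\sigma$. A second use of \eqref{eq:fatou} gives the statement on $K$.
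\end{proof}

\section{Unfoldings of a Cyclic Model}\label{sec:cyclic}

\subsection{Canonical Parameters and Prepared Form}
Let $F_0\in\Ms$ have $b$ distinct turning points in $(0,1)$, all lying on one periodic orbit $(x_k)_{k\in\Z/p\Z}$ of period $p$. We write $x_{t_j}$ for the $j$-th turning point, with $t_1=0$, and we set $S=s^p$. Near $x_k$ we have
$$
F_0^p(x)=x_k+\eta_kS\,|x-x_k|,\qquad \eta_k=\pm1 .
$$
The side of $x_k$ given by $\eta_k$ is its \emph{open side}, and the other one is its \emph{closed side}. Let $l(k)$ be the lap containing the points just on the open side of $x_k$. Then $\eta_{k+1}=(-1)^{l(k)}\eta_k$.

\begin{deff}
Such a map $F_0$ is \emph{cyclic} if moreover $S>2^b$ and $\eta_0=+1$.
\end{deff}

For $F\in\Ms$, let $F_{[l]}$ be the affine map of slope $(-1)^ls$ that agrees with $F$ on $[a_l,a_{l+1}]$. Since $S\neq1$, there are unique real numbers $z_k$, $k\in\Z/p\Z$, with $z_{k+1}=F_{[l(k)]}(z_k)$. They need not form an orbit of $F$. We set
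$$
y_k(x)=\eta_k(x-z_k),\qquad \ep_j=y_{t_j}(a_j).
$$
We call $\ep=(\ep_1,\dots,\ep_b)$ the \emph{canonical parameters} of $F$, and we put $\|\ep\|=\max|\ep_j|$. The vector $\ep$ is an affine function of $(a_1,\dots,a_b)$ and vanishes at $F_0$. We say that $F_0$ is \emph{regular} if $\ep$ vanishes at no other point of $\Ms$.

Fix small disjoint intervals $V_k$ around the $x_k$. For $F$ close to $F_0$ and $x\in V_k$, writing $y=y_k(x)$, we have the \emph{prepared form}
\begin{equation}\label{eq:prepared}
y_{k+1}(F(x))=\begin{cases}
s\max(y,\,2\ep_j-y), &\text{if }k=t_j;\\
sy, &\text{if $x_k$ is not a turning point.}
\end{cases}
\end{equation}
An orbit segment \emph{follows the cycle} if its points lie successively in $V_k,V_{k+1},\dots$. We then denote their coordinates by $y^{(0)},y^{(1)},\dots$.

\begin{lem}\label{lem:escape}
Suppose $\ep^+:=\max_j\ep_j>0$. Along a segment that follows the cycle we have $y^{(n+1)}\geq sy^{(n)}$. For $n\geq p$ we have $y^{(n)}>\ep^+$ and $y^{(n+1)}=sy^{(n)}$. In particular $y^{(p)}>y^{(0)}$.
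\end{lem}
\begin{proof}
The first inequality is clear from \eqref{eq:prepared}. During the first $p$ steps the segment passes a turning point with $\ep_j=\ep^+$. The next coordinate is at least $s\ep^+$. From then on, the maximum in \eqref{eq:prepared} is always attained by $y$. Finally $y^{(p)}$ is positive and at least $Sy^{(0)}$.
\end{proof}

\subsection{The Linear Relation}
An \emph{invariant density} of $F_0$ is a function $\rho\geq0$, not identically zero, with the following properties. It is constant on each component of $[0,1]\setminus\{x_k\}$, it vanishes on the two extreme components, and
$$
s\rho(x')=\sum_{F_0(x)=x'}\rho(x)\qquad\text{for }x'\notin\{x_k\}.
$$
Let $\rho_j$ be its value on the closed side of the $j$-th turning point. Let $\Delta_k$ be its value on the open side of $x_k$ minus its value on the closed side. Among the preimages of $x_{k+1}$, only $x_k$ can be a turning point or a discontinuity of $\rho$. Hence
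\begin{equation}\label{eq:jumps}
s\Delta_{k+1}=\begin{cases}\Delta_k+2\rho_j,&\text{if }k=t_j;\\ \Delta_k,&\text{otherwise.}\end{cases}
\end{equation}

\begin{lem}\label{lem:relation}
For every $F\in\Ms$ we have $\sum_j\rho_j\ep_j=0$.
\end{lem}
\begin{proof}
Write $F_{[l]}(x)=(F_0)_{[l]}(x-\gamma_l)$. Then $a_j-x_{t_j}=\frac12(\gamma_{j-1}+\gamma_j)$, and the numbers $u_k=\eta_k(z_k-x_k)$ satisfy $u_{k+1}=s(u_k-\eta_k\gamma_{l(k)})$. We multiply by $\Delta_{k+1}$, sum over $k$ and use \eqref{eq:jumps}. This gives
\begin{equation}\label{eq:sum}
2\sum_j\rho_ju_{t_j}=\sum_k s\Delta_{k+1}\,\eta_k\gamma_{l(k)}.
\end{equation}
Let $\rho_j^-$ and $\rho_j^+$ be the values of $\rho$ on the left and on the right of $x_{t_j}$. If $x_k$ is not a turning point, then $s\Delta_{k+1}\eta_k$ is the jump of $\rho$ at $x_k$. Summing lap by lap, these indices contribute $\sum_j(\rho_j^-\gamma_{j-1}-\rho_j^+\gamma_j)$ to the right side of \eqref{eq:sum}.

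The index $t_j$ contributes $(\rho_j^-+\rho_j^+)\gamma_j$ if $\eta_{t_j}=1$, and $-(\rho_j^-+\rho_j^+)\gamma_{j-1}$ if $\eta_{t_j}=-1$. In both cases the total for $j$ is $\eta_{t_j}\rho_j(\gamma_{j-1}+\gamma_j)=2\rho_j\eta_{t_j}(a_j-x_{t_j})$. The result follows, since $\ep_j=\eta_{t_j}(a_j-x_{t_j})-u_{t_j}$.
\end{proof}

\subsection{The Fibre}
The \emph{fibre} $\Fib$ is the set of $f\in I_h$ having $F_0$ as a model. It is nonempty by (M2), and it is closed in $I_h$ by Lemma~\ref{lem:models}. For $f_0\in\Fib$ with semiconjugacy $\lambda_0$, we set $J_k=\lambda_0^{-1}(x_k)$. Then $f_0(J_k)\subset J_{k+1}$. The interval $J_{t_j}$ contains $c_j$, and the $J_k$ contain no other critical points.

\begin{lem}\label{lem:unique}
Let $F_0$ be cyclic and regular, and let $f_0\in\Fib$. Then $F_0$ is the only model of $f_0$. If $f\to f_0$ in $I_h$, then all models $(F,\lambda)$ of $f$ tend to $(F_0,\lambda_0)$.
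\end{lem}
\begin{proof}
If $f_0$ has another model then, by convexity, it has a model $(F,\lambda)$ arbitrarily close to $(F_0,\lambda_0)$ with $F\neq F_0$. The map $f_0^p$ sends $J_k$ into itself with at most $2^b$ intervals of monotonicity. Hence $S|\lambda(J_k)|\le2^b|\lambda(J_k)|$, and $\lambda(J_k)$ is a point. These points form a cycle of $F$ through all its turning points, close to $(x_k)$. So they are the $z_k$, and $\ep=0$. This contradicts regularity. The second assertion follows from Lemma~\ref{lem:models}.
\end{proof}

\section{The Obstruction}\label{sec:obstruction}

\subsection{Statement}

\begin{theo}[Obstruction]\label{theo:obstruction}
Let $F_0\in\Ms$ be cyclic and regular, with $s$ algebraic, and let $\rho_1,\dots,\rho_b$ be real algebraic numbers. Suppose that there are a $2$-adic valuation $v$ and an index $j_0$ with
\begin{equation}\label{eq:val}
v(s)=0,\qquad v(\rho_{j_0})<v(\rho_j)\quad\text{for all }j\neq j_0 .
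\end{equation}
Let $C>0$. Then there is no continuous path $(f_r)_{0\le r\le1}$ in $I_h$ such that $f_0\in\Fib$ and every $f_r$ with $r>0$ has a model $(F_r,\lambda_r)$ satisfying
\begin{equation}\label{eq:cone}
\sum_j\rho_j\ep_j=0,\qquad 0<\|\ep\|\le C\max_j\ep_j .
\end{equation}
\end{theo}

The proof occupies the rest of the section. We suppose that such a path exists and we set $g_r=f_r^p$. By Lemma~\ref{lem:unique}, $(F_r,\lambda_r)\to(F_0,\lambda_0)$ as $r\to0$. No continuity of the models is needed for $r>0$. The coordinates $y_k$ and the parameters $\ep_j$ always refer to $F_r$.

\subsection{The Limit Is Parabolic}

\begin{lem}\label{lem:parabolic}
The right endpoint $q$ of $J_0$ satisfies $g_0(q)=q$, $g_0'(q)=1$ and $g_0''(q)>0$. For small $r>0$ we have $g_r(x)>x$ on a fixed neighbourhood of $J_0$. Every orbit of $g_0$ in $J_0$ converges to $q$, and at least one critical orbit of $f_0$ does not contain $q$.
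\end{lem}
\begin{proof}
There is a neighbourhood $W$ of $J_0$ such that, for small $r$, the points of $\lambda_r(W)$ follow the cycle for $p$ steps. Lemma~\ref{lem:escape} gives $\lambda_r(g_r(x))>\lambda_r(x)$ on $W$. Hence $g_r(x)>x$ on $W$ for small $r>0$, and $g_0(x)\geq x$ on $W$.

Since $g_0(J_0)\subset J_0$, we get $g_0(q)=q$. Every fixed point of $g_0$ in $J_0$ is a minimum of $g_0(x)-x$, so its multiplier is $1$. In particular $q\neq c_1$, and all the $J_k$ are nondegenerate. If $g_0''(q)$ were zero, the negative Schwarzian derivative would give $g_0'''(q)<0$, which is incompatible with $g_0(x)\geq x$. Thus $g_0''(q)>0$.

Let $q_k$ be the endpoint of $J_k$ on the open side. Then $f_0(q_k)=q_{k+1}$. When $k=t_j$, both endpoints of $J_k$ are sent to $q_{k+1}$, so the interval between $c_j$ and $q_k$ has the same image as $J_k$.

We start from $[c_1,q]$ and iterate. Each time the image contains a critical point $c_j$, we keep only the part mapped between $c_j$ and $q_{t_j}$. After $p$ steps we obtain a critical point $c_*<q$ of $g_0$ such that $g_0'>0$ on $(c_*,q]$ and $g_0([c_*,q])=g_0(J_0)$.

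Since $g_0(c_*)\geq c_*$, all the fixed points of $g_0$ in $J_0$ lie in $(c_*,q]$. Between two of them $g_0'$ would take a value less than $1$, against the minimum principle. So $q$ is the only one. Orbits in $J_0$ are nondecreasing, hence they converge to $q$. The $g_0$-orbit of $c_*$ stays in $[c_*,q)$, and its $f_0$-orbit contains a critical point. This proves the last assertion.
\end{proof}

We take $U=[q-\delta,q+\delta]\subset W$, and $\varphi,\psi$ as in Section~\ref{sec:prelim}. For each $j$ we choose $m_j\geq p$ such that $f_0^{m_j}(c_j)\in J_0\cap(q-\delta,q]$. We set
$$
w_j(r)=f_r^{m_j}(c_j(r)),\qquad Y_j(r)=y_0\big(\lambda_r(w_j(r))\big).
$$
By \eqref{eq:prepared}, Lemma~\ref{lem:escape} and \eqref{eq:cone}, there is $C_1$ such that
\begin{equation}\label{eq:comparable}
C_1^{-1}\|\ep\|\le Y_j(r)\le C_1\|\ep\|\qquad\text{for all $j$ and all small }r>0 .
\end{equation}

\begin{lem}
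We have $w_j(0)<q$ for every $j$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:parabolic}, $w_i(0)<q$ for some $i$. Suppose $w_j(0)=q$, and fix any $n$. For small $r$ we have $w_j(r)>g_r^n(w_i(r))$, hence $Y_j(r)\geq S^nY_i(r)$. For large $n$ this contradicts \eqref{eq:comparable}.
\end{proof}

So the numbers $\tau_j=\varphi(w_j(0))$ are defined.

\subsection{The Transition Function}

\begin{deff}
The \emph{transition function} of $f_0$ is
$$
\ell(Z)=\lambda_0(\psi(Z))-x_0 .
$$
It is continuous and positive on a left half-line, where $\ell(Z+1)=S\ell(Z)$. We extend it to $\R$ by this equation.
\end{deff}

\begin{lem}\label{lem:fourier}
The $1$-periodic function $\omega(Z)=S^{-Z}\ell(Z)$ has infinitely many nonzero Fourier coefficients of positive index.
\end{lem}
\begin{proof}
As $s>1$, the preimages of the turning points of $F_0$ are dense. Take such a preimage $x$ just to the right of $x_0$, and let $n$ be the first time at which $F_0^n(x)$ is a point $x_k$ of the cycle. Then $F_0^n$ is a local homeomorphism at $x$. So $f_0^n$ maps the endpoints of $\lambda_0^{-1}(x)$ to the two endpoints of $J_k$, and $\lambda_0^{-1}(x)$ is a nondegenerate interval.

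Thus $\ell$ is constant on some interval, without being constant. It is therefore not real analytic, and the real function $\omega$ is not a trigonometric polynomial.
\end{proof}

\begin{prop}[Compatibility Condition]\label{prop:compat}
There are algebraic numbers $C_1',\dots,C_b'$, with $v(C'_{j_0})<v(C'_j)$ for $j\neq j_0$, such that
\begin{equation}\label{eq:compat}
\sum_jC_j'\,\ell(\sigma+\tau_j)=0\qquad\text{for all }\sigma\in\R .
\end{equation}
\end{prop}
\begin{proof}
\textbf{A matrix attached to $f_0$.} We compute $Y_j(r)$ by applying \eqref{eq:prepared} $m_j$ times, starting from $y=\ep_j$. At a passage near $c_i$, the formula is $y\mapsto sy$ if the orbit of $c_j$ is on the open side of $c_i$, and $y\mapsto s(2\ep_i-y)$ if it is on the closed side.

We choose at each step the formula dictated by the orbit of $c_j$ under $f_0$. If this orbit is exactly at $c_i$, we choose the first formula. The outcome is a linear expression $s^{m_j}(A\ep)_j$. The matrix $A$ depends only on $f_0$, and $A-{\rm Id}$ has entries in $2\Z[1/s]$.

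For small $r$ the chosen formula is exact at every step, except possibly when $f_0^k(c_j)=c_i$ with $0<k<m_j$. At such a step the error is at most $2s|\lambda_r(B_r)|$, where $B_r$ is the interval between $f_r^k(c_j(r))$ and $c_i(r)$.

\medskip
\noindent\textbf{Passage to the limit.} Let $K\subset(q-\delta,q)$ be a compact interval containing all the $w_j(0)$ in its interior. Fix a sufficiently negative $\sigma$, and take $r=r_n$ and $N=N_n$ from Proposition~\ref{prop:lavaurs}. Let $\xi_n$ be any sequence tending to $c_j(0)$.

The orbit of $\lambda_r(\xi_n)$ follows the cycle for $m_j+pN$ steps. Since $m_j\geq p$, Lemma~\ref{lem:escape} shows that each of the last $pN$ steps multiplies the coordinate by $s$. Hence
\begin{equation}\label{eq:limit}
S^{N}y_0\big(\lambda_r(f_r^{m_j}(\xi_n))\big)
=y_0\big(\lambda_r(g_r^N(f_r^{m_j}(\xi_n)))\big)\longrightarrow\ell(\tau_j+\sigma).
\end{equation}
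In particular $S^NY_j(r)\to\ell(\tau_j+\sigma)$.

The limit in \eqref{eq:limit} does not depend on the sequence $\xi_n$. Since $B_r$ shrinks to $c_i(0)$, it follows that $S^N|\lambda_r(f_r^{m_i}(B_r))|\to0$. One application of $F_r$ multiplies the length of a short interval by at least $s/2$. So $S^N|\lambda_r(B_r)|\to0$ as well. The errors of the first step are therefore $o(S^{-N})$, and
\begin{equation}\label{eq:Aeps}
S^N(A\ep)_j\longrightarrow s^{-m_j}\ell(\tau_j+\sigma).
\end{equation}

\medskip
\noindent\textbf{The coefficients.} Since $v(s)=0$, the entries of $A-{\rm Id}$ have valuation at least $1$. So $A$ is invertible, and the entries of $A^{-1}-{\rm Id}$ have valuation at least $1$. Let $\tilde\rho$ be the row vector $(\rho_1,\dots,\rho_b)A^{-1}$. Then $v(\tilde\rho_j-\rho_j)\geq1+v(\rho_{j_0})$ for all $j$. Hence $\tilde\rho_{j_0}$ still has strictly the smallest valuation.

By \eqref{eq:cone}, $\sum_j\tilde\rho_j(A\ep)_j=0$. Now \eqref{eq:Aeps} gives \eqref{eq:compat} with $C_j'=s^{-m_j}\tilde\rho_j$, for all sufficiently negative $\sigma$. The equation $\ell(Z+1)=S\ell(Z)$ extends it to all $\sigma$.
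\end{proof}

\subsection{Proof of Theorem~\protect\ref{theo:obstruction}}
We divide \eqref{eq:compat} by $S^\sigma$ and take Fourier coefficients:
$$
\widehat\omega(k)\sum_jC_j'S^{\tau_j}e^{2\pi ik\tau_j}=0\qquad(k\in\Z).
$$
By Lemma~\ref{lem:fourier}, the sum vanishes for infinitely many $k>0$. The Skolem--Mahler--Lech theorem \cite{Lech} states that a complex linear recurrence sequence with infinitely many zeros vanishes on an infinite arithmetic progression. Let $\{k_0+nm\mid n\geq0\}$ be such a progression, with $m\geq1$.

We group the indices $j$ according to the value of $e^{2\pi im\tau_j}$. Geometric sequences with distinct ratios are linearly independent, so the sum over each group vanishes. For the group of $j_0$ we obtain
$$
\sum_{j\,:\ \tau_j-\tau_{j_0}\in\frac1m\Z}C_j'\;S^{\tau_j-\tau_{j_0}}\;e^{2\pi ik_0(\tau_j-\tau_{j_0})}=0 .
$$
Each $C_j'$ is multiplied here by a rational power of $s$ and by a root of unity. Both factors have valuation $0$. So the term $j_0$ has strictly smaller valuation than all the others, and the sum cannot vanish. This contradiction proves the theorem.\qed

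\section{Applications}\label{sec:app}

\subsection{Cubic Polynomials}

\begin{theo}[Cubic Isentropes]\label{theo:cubic}
Let $s\in(1,2)$ be such that $0$ is periodic of period $p$ for the tent map $u\mapsto1-s|u|$, with $s^p>4$. Then the isentrope $I_{\log s}\subset P^2$ is not path connected. These values of $s$ are dense in $(1,2)$ and include $\frac{1+\sqrt5}2$.
\end{theo}
\begin{proof}
It is classical that the slopes with a periodic turning point are dense in $(1,2)$. Only finitely many of them in a compact subinterval satisfy $s^p\le4$. For $s=\frac{1+\sqrt5}2$ we have $p=3$ and $s^3=2+\sqrt5>4$. In all cases $s$ is a root of a polynomial whose coefficients are all $\pm1$. So it is an algebraic unit, and $v(s)=0$ for every $2$-adic valuation.

The set $\Ms$ is parametrised by $a=a_1\in[\frac{s-1}{2s},\frac1s]$, with
$$
a_2=a+\frac{s-1}{2s},\qquad F(a_2)=sa-\frac{s-1}2 .
$$
On the laps $1$ and $2$, the map $F$ coincides with $T(x)=F(a_2)+s|x-a_2|$. For every $a$, the map $T$ is affinely conjugate to the tent map of slope $s$. So $a_2$ has period $p$ for $T$.

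Let $F_0$ be the map with $a=\frac12$. Then $F_0(a_2)=a_1$, and the $T$-orbit of $a_2$ lies in $[a_1,1)$. It is therefore a cycle of $F_0$ through both turning points. The open side of $x_0=a_1$ is the right side, since $a_2$ is a minimum. Thus $F_0$ is cyclic, and $l(k)\in\{1,2\}$ for all $k$.

It follows that, for $a$ close to $\frac12$, the points $z_k$ form the $T$-orbit of $a_2$. Hence
$$
\ep_2=0,\qquad \ep_1=a_1-F(a_2)=(s-1)\left(\tfrac12-a\right).
$$
These formulas hold on all of $\Ms$, because $\ep$ is affine. So $F_0$ is regular. With $(\rho_1,\rho_2)=(0,1)$, condition \eqref{eq:val} holds, and \eqref{eq:cone} holds whenever $a<\frac12$.

Let $\mathcal B$ be the set of $f\in I_h$ having a model with $a\geq\frac12$. It contains $\Fib$, and it is closed by Lemma~\ref{lem:models}. By (M2), some $f\in I_h$ has a model with $a<\frac12$. This $f$ is not in $\mathcal B$. Otherwise $F_0$ would also be a model of $f$ by convexity, against Lemma~\ref{lem:unique}.

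Suppose that a path in $I_h$ joins $f$ to $\mathcal B$. We stop it when it first meets $\mathcal B$ and we reverse it. We get a path with $f_0\in\mathcal B$ and $f_r\notin\mathcal B$ for $r>0$. The models of $f_r$ have $a<\frac12$. By Lemma~\ref{lem:models}, $f_0$ has a model with $a\le\frac12$, and so $f_0\in\Fib$ by convexity. This contradicts Theorem~\ref{theo:obstruction}.
\end{proof}

\subsection{Polynomials of Arbitrary Degree}
For $b\geq3$ the set $\Ms$ has dimension at least $2$, and a path could go around a fibre. We therefore look for a fibre that cannot be entered from any direction.

\begin{theo}[Isentropes in All Degrees]\label{theo:all}
For every $b\geq2$ there are values $h<\log(b+1)$, arbitrarily close to $\log(b+1)$, for which $I_h\subset P^b$ is not path connected.
\end{theo}

We deduce the theorem from the following construction, whose proof is postponed.

\begin{prop}\label{prop:construction}
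There are algebraic numbers $s<b+1$, arbitrarily close to $b+1$, for which $\Ms$ contains a regular cyclic map $F_0$ with the following properties. Its turning values lie in $(0,1)$, and it has an invariant density for which the $\rho_j$ are positive algebraic numbers satisfying \eqref{eq:val}.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{theo:all}]
Since the $\rho_j$ are positive, Lemma~\ref{lem:relation} and regularity show that every $F\neq F_0$ in $\Ms$ satisfies \eqref{eq:cone}, with a uniform constant $C$. The fibre $\Fib$ is closed and nonempty. It is not all of $I_h$, as we see by applying (M2) and Lemma~\ref{lem:unique} to a map $F\neq F_0$ close to $F_0$. A path from $I_h\setminus\Fib$ to $\Fib$, stopped when it first meets $\Fib$ and then reversed, would contradict Theorem~\ref{theo:obstruction}.
\end{proof}

\subsubsection{Proof of Proposition~\protect\ref{prop:construction}}

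\noindent\textbf{The itinerary.} Let $\kappa$ be a large integer. We choose a power of two $p\geq4$ and integers $0=t_1<\dots<t_b<t_{b+1}=p$, with $t_{j+1}-t_j\geq\kappa+5$, such that
\begin{equation}\label{eq:times}
t_2-t_1\text{ is odd},\qquad t_{2i}-t_{2i-1}\text{ is even for }2\le i\le b/2 .
\end{equation}
To every other time $k\in(0,p)$ we assign a letter $\Lt$ or $\Rt$, standing for the first or the last lap. Let $E$ be the set of times with letter $\Lt$. We want
\begin{equation}\label{eq:parity}
\#E\text{ even},\qquad \sum_{k\in E}k\text{ odd}.
\end{equation}
\begin{itemize}
\item If $b$ is odd, the letter is $\Rt$ at the times $t_j+1$ for odd $j\le b$ and $t_j-1$ for even $j\le b$. It is $\Lt$ at all other times. Then $\#E=p-2b$, and $\sum_Ek\equiv\frac{p(p-1)}2+b\equiv1\pmod 2$.
\item If $b$ is even, the letter between $t_j$ and $t_{j+1}$ is $\Rt$ for $j$ odd and $\Lt$ for $j$ even, except at the times $p-2$ and $p-1$. The four choices of letters at these two times give the four possible pairs of parities. We take the one for which \eqref{eq:parity} holds.
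\end{itemize}

\medskip
\noindent\textbf{The map.} For small $d_1,\dots,d_b\geq0$, consider the map of constant slope with turning values $F(a_j)=1-d_j$ for $j$ odd and $F(a_j)=d_j$ for $j$ even. Its slope and its turning points are given by
\begin{equation}\label{eq:d}
s=b+1-2\sum_jd_j,\qquad sa_j=j-2(d_1+\dots+d_{j-1})-d_j .
\end{equation}
The inverses of its two extreme branches are $G_\Lt(x)=x/s$, and $G_\Rt(x)=1-(1-x)/s$ for $b$ even or $G_\Rt(x)=1-x/s$ for $b$ odd.

Let $j^+$ be the successor of $j$ modulo $b$. We require that $F(a_j)$ be the image of $a_{j^+}$ under the composition of the maps $G_\Lt,G_\Rt$ spelled by the letters between $t_j$ and $t_{j+1}$. Because of the long blocks of equal letters, these equations take the form
\begin{equation}\label{eq:fixed}
d_j=s^{-\kappa_j}\Lambda_j(a_{j^+}),\qquad\kappa_j\geq\kappa .
\end{equation}
Here $\Lambda_j$ is an affine map sending $(0,1)$ into itself. Its coefficients are integer polynomials in $1/s$, taken from a finite list that does not depend on $\kappa$.

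For large $\kappa$, Brouwer's theorem gives a solution with $0<d_j\le2^{-\kappa}$. Let $F_0$ be the resulting map. Its slope satisfies $2<s<b+1$ and tends to $b+1$ as $\kappa\to\infty$.

We check that the points produced by $G_\Lt$ and $G_\Rt$ lie inside the first and the last lap. The map $G_\Lt$ is only applied to turning points, to their images under at most two maps $G$, and to points less than $1/s$. These points stay at a distance from $1$ that is bounded below independently of $\kappa$. So they lie in the interior of the image $[0,1-d_1]$ of the first lap. In the same way, $G_\Rt$ is only applied to points bounded away from $0$ when $b$ is even, and bounded away from $1$ when $b$ is odd. These lie in the interior of the image of the last lap.

Thus $F_0$ has a cycle of period $p$ with $x_{t_j}=a_j$ and the prescribed letters. Following the orientation along the itinerary, we find that the open side of $a_j$ is the right side for $j$ odd and the left side for $j$ even. As $S>2^b$, the map $F_0$ is cyclic.

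For fixed $s$, the condition $\ep=0$ is the system \eqref{eq:fixed}. By \eqref{eq:d} this system is affine in $d$, and its right side is a contraction. Hence $F_0$ is regular, and $d_j\in\Q(s)$.

\medskip
\noindent\textbf{The density.} The $p-1$ intervals between consecutive points of the cycle form a Markov partition of its convex hull. Since $s>2$, the images of any interval grow until they contain two turning points. The next image contains all the turning points, and the one after that covers the convex hull. So the transition matrix is primitive.

The lengths of the intervals form a positive eigenvector with eigenvalue $s$. So $s$ is the Perron eigenvalue, and it is an algebraic integer. The Perron vector of the transposed matrix gives an invariant density $\rho$ with values in $\Q(s)$, which is positive on the convex hull. All the turning points are interior to the convex hull, so every $\rho_j$ is positive.

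\medskip
\noindent\textbf{Choice of the valuation.} We claim that $v(s-1)<1$ for some $2$-adic valuation $v$, provided $\kappa$ is large. Otherwise $\theta=(s-1)/2$ is an algebraic integer. Fix $n$ with $(13/16)^n(b+3)<1$. Then
$$
Q=\big(\theta(\theta+1)\big)^n(b+1-s)=\Big(\frac{s^2-1}4\Big)^n(b+1-s)
$$
is a nonzero algebraic integer.

Let $s'$ be a conjugate of $s$, and let $Q'$ and $d_j'$ be the corresponding conjugates of $Q$ and $d_j$. If $|s'|\le\frac32$, then $|Q'|<1$ by the choice of $n$. If $|s'|>\frac32$, the conjugates of \eqref{eq:d} and \eqref{eq:fixed} give
$$
\max_j|d_j'|\le C_b\,(2/3)^\kappa\,\big(1+\max_j|d'_j|\big),
$$
where $C_b$ depends only on $b$. Then $|b+1-s'|=O((2/3)^\kappa)$, and again $|Q'|<1$ for large $\kappa$. So the norm of $Q$ is a nonzero integer of modulus less than $1$, which is absurd. We fix $v$ as in the claim.

\medskip
\noindent\textbf{The valuations of the $\rho_j$.} We normalise $\rho$ so that the least valuation of its values is $0$. Congruences below are taken in the valuation ring of $v$. By \eqref{eq:jumps}, $\Delta_k\equiv s\Delta_{k+1}\pmod2$ for all $k$.

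The values of $\rho$ are sums of terms $\pm\Delta_k$, so some $\Delta_k$ is a unit. Going once around the cycle gives $s^p\equiv1\pmod 2$. Hence $v(s)=0$, all the $\Delta_k$ are units, and $\Delta_k\equiv s^{-k}\Delta_0\pmod2$. Since $p$ is a power of two, $s$ reduces to $1$ in the residue field. Thus $\varpi=s^{-1}-1$ satisfies $0<v(\varpi)<1$.

Let $x$ be a point off the cycle, and let $E_x$ be the set of $k\in[0,p)$ with $x_k<x$. Then
$$
\rho(x)\equiv\Delta_0\sum_{k\in E_x}(1+\varpi)^k\equiv\Delta_0\Big(\#E_x+\varpi\sum_{k\in E_x}k\Big)\pmod{(2,\varpi^2)} .
$$
For $\rho_1$ we take $x$ just to the left of $a_1$, so that $E_x=E$. By \eqref{eq:parity}, $v(\rho_1)=v(\varpi)$.

For $j\geq2$, the closed side of $a_j$ is its right side if $j$ is even and its left side if $j$ is odd. The inner laps contain no point of the cycle in their interior. So $E_x=E\cup\{t_1,\dots,t_{2i}\}$ with $i=\lfloor j/2\rfloor\geq1$. By \eqref{eq:times} and \eqref{eq:parity}, both $\#E_x$ and $\sum_{E_x}k$ are even. Hence
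$$
v(\rho_j)\geq\min\big(1,2v(\varpi)\big)>v(\varpi)=v(\rho_1).
$$
This is \eqref{eq:val} with $j_0=1$.\qed

\subsection{Contractibility and Local Connectedness}

\begin{cor}\label{cor:final}
The isentropes of Theorems~\ref{theo:cubic} and~\ref{theo:all} are connected, but they are neither contractible nor locally connected.
\end{cor}
\begin{proof}
They are connected by \cite{MTr,BvS15}. They are not contractible, since a contractible space is path connected. The entropy is continuous on $P^b$, so they are locally compact metric spaces. A connected and locally connected space of this kind is path connected. Hence they are not locally connected.
\end{proof}

\begin{rem}
The obstruction requires a periodic orbit through all the turning points of a model, so it only concerns countably many values of $h$. We do not know whether the remaining cubic isentropes are path connected. Nor do we know whether the isentropes that are not path connected occur for a dense set of $h$ in the whole interval $(0,\log(b+1))$.
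\end{rem}

\begin{thebibliography}{99}

\bibitem{BS}
V.~Baladi and D.~Smania.
\newblock Linear response formula for piecewise expanding unimodal maps.
\newblock {\em Nonlinearity}, 21:677--711, 2008.

\bibitem{BvS13}
H.~Bruin and S.~van Strien.
\newblock On the structure of isentropes of polynomial maps.
\newblock {\em Dyn. Syst.}, 28:381--392, 2013.

\bibitem{BvS15}
H.~Bruin and S.~van Strien.
\newblock Monotonicity of entropy for real multimodal maps.
\newblock {\em J. Amer. Math. Soc.}, 28:1--61, 2015.

\bibitem{Dou}
A.~Douady.
\newblock Does a Julia set depend continuously on the polynomial?
\newblock {\em Proc. Sympos. Appl. Math.}, 49:91--138, 1994.

\bibitem{GR}
J.~Godin and C.~Rousseau.
\newblock Analytic classification of generic unfoldings of antiholomorphic parabolic fixed points of codimension~1, 2021, arXiv:2105.10348.

\bibitem{HS}
J.H. Hubbard and D.~Schleicher.
\newblock Multicorns are not path connected.
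\newblock In {\em Frontiers in complex dynamics}, pages 73--102. Princeton Univ. Press, 2014.

\bibitem{IM}
H.~Inou and S.~Mukherjee.
\newblock Discontinuity of straightening in anti-holomorphic dynamics: I, arXiv:1605.08061.

\bibitem{KN}
Y.~Komori and S.~Nakane.
\newblock Landing property of stretching rays for real cubic polynomials.
\newblock {\em Conform. Geom. Dyn.}, 8:87--114, 2004.

\bibitem{Koz}
O.~Kozlovski.
\newblock On the structure of isentropes of real polynomials.
\newblock {\em J. Lond. Math. Soc.}, 100:159--182, 2019.

\bibitem{Lav}
P.~Lavaurs.
\newblock {\em Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques}.
\newblock Th\`ese, Universit\'e Paris-Sud, 1989.

\bibitem{Lech}
C.~Lech.
\newblock A note on recurring series.
\newblock {\em Ark. Mat.}, 2:417--421, 1953.

\bibitem{dMvS}
W.~de~Melo and S.~van Strien.
\newblock {\em One-dimensional dynamics}.
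\newblock Springer, 1993.

\bibitem{Mil}
J.~Milnor.
\newblock Remarks on iterated cubic maps.
\newblock {\em Experiment. Math.}, 1:5--24, 1992.

\bibitem{MT}
J.~Milnor and W.~Thurston.
\newblock On iterated maps of the interval.
\newblock In {\em Dynamical systems}, Lecture Notes in Math. 1342, pages 465--563. Springer, 1988.

\bibitem{MTr}
J.~Milnor and C.~Tresser.
\newblock On entropy and monotonicity for real cubic maps.
\newblock {\em Comm. Math. Phys.}, 209:123--178, 2000.

\bibitem{Shi}
M.~Shishikura.
\newblock Bifurcation of parabolic fixed points.
\newblock In {\em The Mandelbrot set, theme and variations}, pages 325--363. Cambridge Univ. Press, 2000.

\bibitem{vS}
S.~van Strien.
\newblock Milnor's conjecture on monotonicity of topological entropy: results and questions.
\newblock In {\em Frontiers in complex dynamics}. Princeton Univ. Press, 2014.

\bibitem{Tio}
G.~Tiozzo.
\newblock Galois conjugates of entropies of real unimodal maps.
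\newblock {\em Int. Math. Res. Not.}, 2020(2):607--640, 2020.

\end{thebibliography}

\end{document}
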